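\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{Property}[theo]{Property}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\bf Remark}
\newtheorem{exem}[theo]{\bf Example}
\newtheorem{defi}[theo]{\bf Definition}
\newtheorem{ques}[theo]{\bf Question}
\newtheorem{claim}[theo]{\bf Claim}
\newtheorem{fact}[theo]{\bf Fact}

\title{Robustly trivial centralizers of hyperbolic\\ and partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

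\begin{document}
\maketitle

\begin{abstract}
Smale asked whether most diffeomorphisms of a closed manifold commute only with their iterates. Among $C^\infty$ diffeomorphisms satisfying Axiom $A$ and strong transversality, Palis and Yoccoz proved this on a residual set, and on an open and dense set under additional hypotheses. We remove these hypotheses: in every dimension, the centralizer is trivial on an open and dense subset of the $C^\infty$ Axiom $A$ diffeomorphisms without cycles. The same holds among all $C^\infty$ partially hyperbolic diffeomorphisms with one dimensional center. The proof rests on the trace left by a stable plane field on a fundamental domain of an unstable curve or surface.
\end{abstract}

\section*{}

A theorem of Kopell \cite{Ko} says that, in an open and dense set of smooth diffeomorphisms of the circle, each map commutes only with its iterates. Let $M$ be a closed connected manifold of dimension $n\ge2$, and let $\Diff(M)$ be the group of its $C^\infty$ diffeomorphisms, with the $C^\infty$ topology. The \emph{centralizer} of $f\in\Diff(M)$ is
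\[Z(f):=\{g\in\Diff(M):\ g\circ f=f\circ g\}.\]
It is \emph{trivial} if it is equal to $\{f^k:\ k\in\Z\}$.

Smale's twelfth problem \cite{Sm} asks whether the diffeomorphisms with trivial centralizer are dense. Its strongest form asks whether they contain an open and dense set (see \cite{BCW}). In class $C^1$, they are residual by Bonatti, Crovisier and Wilkinson \cite{BCW}, while the strongest form is false \cite{BCVW}. In class $C^\infty$ the problem has mostly been studied in two settings, and we shall treat both by one argument.

The first is uniform hyperbolicity. A diffeomorphism satisfies \emph{Axiom $A$} if its nonwandering set is hyperbolic and its periodic points are dense in this set. We denote by $\cA(M)\subset\Diff(M)$ the open set of Axiom $A$ diffeomorphisms whose basic sets form no cycle. It contains those which satisfy Axiom $A$ and strong transversality ($AS$), and in particular the Anosov diffeomorphisms.

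\begin{theo}[Palis--Yoccoz \cite{PY1,PY2}]
The centralizer is trivial on a residual subset of the $AS$ diffeomorphisms. It is trivial on an open and dense subset of each of the following classes: $AS$ diffeomorphisms of surfaces, $AS$ diffeomorphisms with a periodic sink or source, and Anosov diffeomorphisms of tori.
\end{theo}

Fisher replaced strong transversality by the absence of cycles in the residual statement and on surfaces \cite{Fi1}, and obtained an open and dense statement on the basins of non-Anosov codimension one attractors \cite{Fi2}. Rocha and Varandas proved a generic statement for the restriction to a basic set \cite{RV}. As far as we know, the open and dense statement for arbitrary attractors, left open by Palis and Yoccoz, has remained unproved. Our first theorem settles it.

\begin{theo}[Main result]\label{A}
There is an open and dense subset of $\cA(M)$ whose elements have trivial centralizer.
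\end{theo}

\begin{exem}
Let $f$ be the product of a north--south map of a sphere with an Anosov map of $\mathbb T^4$ whose stable and unstable bundles are two dimensional. Then $f$ is $AS$ and not Anosov, and it has no sink, no source, and no attractor or repeller of codimension one. Theorem \ref{A} applies near $f$. It also applies to the Anosov diffeomorphisms of any manifold, with no need for a classification.
\end{exem}

The second setting is partial hyperbolicity. A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ nonzero, and a Riemannian metric such that unit vectors $v_s,v_c,v_u$ of these bundles at a common point satisfy
\[\|Df(v_s)\|<\min(1,\|Df(v_c)\|),\qquad \|Df(v_u)\|>\max(1,\|Df(v_c)\|).\]
The bundles $E^s$ and $E^u$ are tangent to the \emph{strong foliations}, which depend continuously on $f$ \cite{HPS}. The map is \emph{accessible} if any two points are joined by a finite chain of arcs, each contained in a strong leaf. It is \emph{stably accessible} if all nearby maps are accessible.

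Burslem \cite{Bu} proved discreteness and triviality results for certain classes of such maps, among them perturbations of time-one maps of Anosov flows. Damjanovi\'c, Wilkinson and Xu \cite{DWX} described the centralizers of conservative perturbations of several algebraic examples. The next theorem does not refer to any model.

\begin{theo}\label{B}
Among the stably accessible partially hyperbolic elements of $\Diff(M)$ which have a hyperbolic periodic point, there is an open and dense subset whose elements have trivial centralizer.
\end{theo}

When $\dim E^c=1$, both hypotheses hold densely, by \cite{BHHTU} and \cite{GS}. Hence:

\begin{coro}\label{C}
Among the partially hyperbolic elements of $\Diff(M)$ with one dimensional center, there is an open and dense subset whose elements have trivial centralizer.
\end{coro}

Let us explain why openness is the difficulty. As in \cite{Ko,PY1}, a commuting map is studied through its derivative at a periodic point $p$. This derivative lies in a diagonal group, which is not compact even modulo the iterates of $f$. Its elements can be ruled out one at a time, but new symmetries might then come from infinity under arbitrarily small perturbations. The noncompact directions do occur: a hyperbolic automorphism of $\mathbb T^3$ with real spectrum has a copy of $\Z^2$ in its centralizer.

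Our argument resembles an idea of Berger's construction of trellises of laminations \cite{Be}, which goes back to the tubular families of Palis--Smale \cite{PS} and de Melo \cite{dM}. There, the laminations inherited from the basic sets lying in the future are read on a compact fundamental domain of an unstable manifold, adjusted on this domain, and spread by the dynamics. In \cite{Be} the adjustment makes the laminations compatible, so as to build a conjugacy. We adjust their tangent planes so as to forbid every smooth self-conjugacy other than the iterates. No theorem of \cite{Be} is needed for this.

We read these planes only along the strongest unstable curve or surface of $p$, in a frame transported from $p$. The orbit space of this curve or surface, with $p$ removed, is a \emph{compact group}. A four-point identity tests whether an element of this group can come from a commuting map, and the other eigenvalues of that map cancel out of the test. This is what gives openness. The position of the stable bundle along the unstable manifold of a periodic point was used earlier for another purpose, as an obstruction to the smoothness of Anosov splittings (see \cite{Ha}).

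We do not solve Smale's problem outside the above classes. Also, the number of derivatives that we use depends on the rates of the dynamics, so the proof leaves the following open.

\begin{ques}
Does Theorem \ref{A} hold in class $C^r$ for each fixed finite $r\ge2$?
\end{ques}

\section{Geometry and dynamics along an unstable axis}

To prove the theorems, it suffices to show that every nonempty open subset $\cU$ of the class considered contains a nonempty open set of maps with trivial centralizer. We are therefore free to \emph{shrink} $\cU$ finitely many times, that is, to replace it by a nonempty open subset.

We use the following classical properties of $f\in\cA(M)$ (see \cite{Sh,Bo}). It has finitely many attractors, and the union of their basins is dense in $M$. The attractors of nearby maps are their continuations. If $p$ is a periodic point of an attractor, then $W^u(p)$ lies in the attractor, and the stable manifold of the orbit of $p$ is dense in the basin. An attractor is \emph{nontrivial} if it is not a periodic sink; its stable and unstable bundles are then both nonzero.

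Until the end of Section \ref{first}, $p=p_f$ is a hyperbolic periodic point of period $\tau$ which depends continuously on $f\in\cU$, and one of the following cases holds:
\begin{itemize}
\item[(A)] $\cU\subset\cA(M)$ and $p$ belongs to a nontrivial attractor;
\item[(S)] $\cU\subset\cA(M)$ and $p$ is a source;
\item[(P)] the elements of $\cU$ are partially hyperbolic.
\end{itemize}
We denote by $\cO$ the orbit of $p$, and we put $h:=f^\tau$ and $\Lambda:=D_ph$. In all three cases the spectral radius of $\Lambda$ is greater than $1$.

\subsection{Dynamics near the periodic orbit}

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\Lambda$, with $\lambda:=\lambda_1$ of maximal modulus. We shrink $\cU$ so that one constant $L>1$ is a Lipschitz constant of $f$ and $f^{-1}$ for all $f\in\cU$, and so that $\inf_{\cU}|\lambda|>1$. We fix an integer $N$, as large as we wish, such that
\begin{equation}\label{q}
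q:=\sup_{\cU}\,L^{2\tau}|\lambda|^{-N}<1 .
\end{equation}
The following conditions hold on an open and dense subset of $\cU$, by the Kupka--Smale theorem and a perturbation of the derivative at $p$. We shrink $\cU$ so that they hold on all of it.
\begin{itemize}
\item[$(i)$] The fixed points of $h$ are hyperbolic, and $\det Dh\ne\det\Lambda$ at those outside $\cO$.
\item[$(ii)$] The $\lambda_i$ are simple, and two of them have the same modulus only if they are conjugate.
\item[$(iii)$] $\lambda_i\neq\lambda_1^{\alpha_1}\cdots\lambda_n^{\alpha_n}$ for all $i$ and all multi-indices $\alpha$ with $2\le|\alpha|\le N$.
\end{itemize}
By $(iii)$, a polynomial change of coordinates gives a chart centered at $p$ in which
\begin{equation}\label{nf}
h(x)=\Lambda x+O(|x|^{N+1}),\qquad D_xh=\Lambda+O(|x|^N).
\end{equation}
After shrinking $\cU$, the chart depends continuously on $f$, it depends only on the germ of $f$ along $\cO$, and the remainders are uniform. By $(ii)$ we can also put $\Lambda$ in real block diagonal form, so that it is diagonal in a basis $(e_1,\dots,e_n)$ of $\mathbb C^n$ independent of $f$. Let $\F\subset\R^n$ be the block of $\lambda$. We identify it with $\R$ or $\mathbb C$, in such a way that $\Lambda$ acts on it as multiplication by $\lambda$.

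Put $Z_p(f):=\{g\in Z(f):\ g(p)=p\}$.

\begin{fact}\label{jet}
For every $g\in Z(f)$ there is $k\in\Z$ such that $f^{-k}g\in Z_p(f)$. Every $g\in Z_p(f)$ has the form
\[g(x)=Ax+O(|x|^{N+1}),\]
where $A$ is diagonal in the basis $(e_i)_i$.
\end{fact}
\begin{proof}
The map $g$ permutes the fixed points of $h$ and preserves $\det Dh$ on them. Thus $g(p)\in\cO$ by $(i)$. If $g(p)=p$, then $A:=D_pg$ commutes with $\Lambda$, and so is diagonal by $(ii)$. Suppose that the first nonzero nonlinear homogeneous term $Q$ of $g$ has degree at most $N$. By \eqref{nf}, the relation $gh=hg$ gives $Q\circ\Lambda=\Lambda\circ Q$. This contradicts $(iii)$.
\end{proof}

We denote by $a_1,\dots,a_n$ the diagonal entries of $A$ and we put $a(g):=a_1$. Then $A$ acts on $\F$ as multiplication by $a(g)$. The map $g\in Z_p(f)\mapsto a(g)\in\F^*$ is a homomorphism, and $a(h)=\lambda$.

\subsection{The axis and its frame}

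The next construction is the usual limit formula for linearizations, restricted to $\F$. Near $p$, the chart identifies the tangent spaces with $\R^n$.

\begin{prop}\label{axis}
For every $u\in\F$, the limits
\[\phi(u):=\lim_{k\to\infty}h^k(\lambda^{-k}u)\in M,\qquad
\Psi(u):=\lim_{k\to\infty}D_{\phi(\lambda^{-k}u)}h^k\circ\Lambda^{-k}:\ \R^n\to T_{\phi(u)}M\]
exist and depend continuously on $(f,u)$. Moreover:
\begin{itemize}
\item[(a)] $\phi$ is injective, $\phi(0)=p$, and each $\Psi(u)$ is invertible.
\item[(b)] If $g\in Z_p(f)$, $A=D_pg$ and $a=a(g)$, then
\[g(\phi(u))=\phi(au)\quad\text{and}\quad Dg\circ\Psi(u)=\Psi(au)\circ A.\]
\item[(c)] $\phi(u)$ and $\Psi(u)$ are unchanged by a small perturbation which coincides with $f$ near $\cO$ and near each point $f^{-k}(\phi(u))$, $k\ge1$.
\end{itemize}
\end{prop}
\begin{proof}
Put $\phi_k(u):=h^k(\lambda^{-k}u)$. This is defined for all $k\ge0$ if $u$ is small, and for all large $k$ if $u$ is bounded. By \eqref{nf} and \eqref{q},
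\[d(\phi_{k+1}(u),\phi_k(u))\le L^{\tau k}\,d\big(h(\lambda^{-k-1}u),\lambda^{-k}u\big)\le Cq^k|u|^{N+1}.\]
So $(\phi_k)_k$ converges locally uniformly in $(f,u)$, and $h(\phi(u))=\phi(\lambda u)$. Near $0$ we have $\phi_k(u)=u+O(|u|^{N+1})$ uniformly in $k$, and the same holds for $\phi$. If $\phi(u)=\phi(v)$, then $\phi(\lambda^{-k}u)=\phi(\lambda^{-k}v)$ for all $k$. Hence $\lambda^{-k}(u-v)=O(|\lambda|^{-k(N+1)})$, and $u=v$.

Let $\Psi_k(u)$ be the $k$-th term of the second sequence. Then
\[\Psi_{k+1}(u)-\Psi_k(u)=D_{\phi(\lambda^{-k}u)}h^k\circ\big(D_{\phi(\lambda^{-k-1}u)}h-\Lambda\big)\circ\Lambda^{-k-1}=O(q^k|u|^N).\]
So $\Psi$ exists and is continuous. It satisfies $\Psi(0)=\mathrm{id}$ and $Dh\circ\Psi(u)=\Psi(\lambda u)\circ\Lambda$. Therefore it is invertible near $0$, and then everywhere. This proves (a).

Let us prove (b). By Fact \ref{jet},
\[g(\phi_k(u))=h^k\big(g(\lambda^{-k}u)\big)=h^k\big(\lambda^{-k}au+O(|\lambda|^{-k(N+1)})\big),\]
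which is at distance $O(q^k)$ from $\phi_k(au)$. This gives the first equality. We now differentiate $gh^k=h^kg$ at $\phi(\lambda^{-k}u)$. Since $A$ commutes with $\Lambda$, we obtain
\[Dg\circ\Psi_k(u)=D_{\phi(\lambda^{-k}au)}h^k\circ\big(A+O(|\lambda|^{-kN})\big)\circ\Lambda^{-k}=\Psi_k(au)\circ A+O(q^k).\]

Finally, if $u$ is small, all the points $h^j(\lambda^{-k}u)=\phi_j(\lambda^{j-k}u)$, $0\le j\le k$, are close to $p$. So the germs of $\phi$ and $\Psi$ at $0$ depend only on the germ of $f$ along $\cO$. Their values at any $u$ are deduced from these germs by iterating along the backward orbit of $\phi(u)$. This proves (c).
\end{proof}

We call $\phi(\F)\subset W^u(p)$ the \emph{axis} of $p$. For $u\in\F^*$ the point $\phi(u)$ is not periodic. The unstable manifolds of distinct points of $\cO$ are disjoint, so $\phi(u)$ and $\phi(v)$ lie on the same $f$-orbit if and only if $v\in\lambda^\Z u$.

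\subsection{The stable plane field and its trace}

In cases (A) and (P), after shrinking $\cU$, we have the usual unstable cones. Namely, there are a Riemannian metric, a compact set $V$, and a continuous field of closed symmetric cones $\mathcal C$ on $V$ around $E^u$, with the following properties for every $f\in\cU$. The interior of $V$ contains $f(V)$ and $W^u(p)$. The map $Df$ sends the nonzero vectors of $\mathcal C$ into the interior of $\mathcal C$, and expands them by a uniform factor. In case (P) we take $V=M$. In case (A), $V$ is a trapping neighborhood of the attractor.

\begin{prop}\label{field}
After shrinking $\cU$, each $f\in\cU$ has an $f$-invariant, open and dense set $B_f\subset M$, endowed with a field $E_f$ of proper nonzero tangent subspaces, such that:
\begin{itemize}
\item[(a)] The set $\{(f,x):\ x\in B_f\}$ is open, and $E_f(x)$ is continuous on it. In particular its dimension is locally constant.
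\item[(b)] If $g\in Z(f)$, then $g(B_f)=B_f$ and $Dg(E_f(x))=E_f(g(x))$.
\item[(c)] If $f'\in\cU$ coincides with $f$ near the closure of the forward orbit of $x\in B_f$, then $x\in B_{f'}$ and $E_{f'}(x)=E_f(x)$.
\end{itemize}
In cases {\rm(A)} and {\rm(P)}, the set $B_f$ contains $W^u(p)$.
\end{prop}
\begin{proof}
In case (P), put $B_f:=M$ and $E_f:=E^s\oplus E^c$. Property (a) is the continuity of dominated splittings. Property (b) follows from their uniqueness when the dimensions are given. Property (c) holds because the nonzero vectors of $E_f$ are those whose forward iterates never enter $\mathcal C$.

In cases (A) and (S) we work in each basin separately. The basin of a nontrivial attractor is put entirely in $B_f$. There $E_f$ is the tangent field to the stable lamination:
\[E_f(x):=\{v\in T_xM:\ \|Df^k(v)\|\to0\ \text{ as }k\to+\infty\}.\]
Property (a) is classical. Properties (b) and (c) follow from the formula, since $Z(f)$ permutes the nontrivial attractors.

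Now let $s$ be a periodic sink, and let $h_s$ be the first iterate of $f$ which fixes it. We shrink $\cU$ so that the eigenvalues of all the sinks satisfy $(ii)$. Let $\mu$ be an eigenvalue of $D_sh_s$ of maximal modulus. Let $\ell$ be a nonzero real-linear form such that $\ell\circ D_sh_s=\mu\ell$, with values in $\R$ if $\mu$ is real and in $\mathbb C$ otherwise. It is surjective, and unique up to a scalar. Using a chart centered at $s$, put
\[\kappa_s(x):=\lim_{k\to\infty}\mu^{-k}\,\ell(h_s^k(x)),\qquad x\in W^s(s).\]
For every $\epsilon>0$, both $h_s^k(x)$ and $D_xh_s^k$ are $O((|\mu|+\epsilon)^k)$. Also $\ell\circ h_s-\mu\ell$ vanishes at $s$ together with its derivative. So the difference of two consecutive terms is $O(|\mu|^{-k}(|\mu|+\epsilon)^{2k})$ in the $C^1$ norm, and the sequence converges in $C^1$, locally uniformly in $(f,x)$.

We have $D_s\kappa_s=\ell$ and $\kappa_s\circ h_s=\mu\kappa_s$. Thus $\kappa_s$ is a submersion on $W^s(s)$, and $\{\kappa_s\ne0\}$ is open and dense in $W^s(s)$. We put this set in $B_f$, with the hyperplane field
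\[E_f:=\ker d|\kappa_s|.\]
If $g\in Z(f)$, then $g(s)$ is a sink with the same eigenvalues as $s$. The nonlinear terms of $g$ disappear in the limit, by the above estimate, so $\kappa_{g(s)}\circ g$ is a nonzero constant multiple of $\kappa_s$. This gives (b), and shows that $E_f$ does not depend on the chart. Properties (a) and (c) follow from the construction.

The set $B_f$ is dense because the union of the basins is dense.
\end{proof}

Let $\Gr$ be the disjoint union of the Grassmannians of $d$-planes of $\R^n$, for $0<d<n$.

\begin{defi}
The \emph{trace} of $E_f$ on the axis is the map
\[\sigma_f(u):=\Psi(u)^{-1}\big(E_f(\phi(u))\big)\in\Gr,\]
defined at the points $u\in\F^*$ such that $\phi(u)\in B_f$.
\end{defi}

Propositions \ref{axis} and \ref{field} give at once:

\begin{Property}\label{equiv}
The map $(f,u)\mapsto\sigma_f(u)$ is continuous and its domain is open. If $g\in Z_p(f)$ and $\sigma_f(u)$ is defined, then
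\[\sigma_f\big(a(g)\,u\big)=D_pg\big(\sigma_f(u)\big).\]
\end{Property}

In particular, with $g=h$, the trace is determined by its restriction to the fundamental domain $\{1\le|u|\le|\lambda|\}$.

\section{Perturbation of the trace}

We now show that finitely many values of the trace, taken on distinct orbits, can be moved independently.

\begin{prop}\label{pert}
Let $f\in\cU$, let $u_1,\dots,u_m\in\F^*$ be distinct modulo $\lambda^\Z$, and let $G$ be a dense subset of $\Gr^m$. Then there is $f'$ arbitrarily close to $f$, and equal to $f$ near $\cO$, such that $(\sigma_{f'}(u_1),\dots,\sigma_{f'}(u_m))$ is defined and belongs to $G$.
\end{prop}

The obstacle is recurrence: the orbit of one of the points $\phi(u_i)$ may come back to the place where we perturb. It is removed by the next lemma, whose proof is postponed to the end of this section.

\begin{lemm}\label{avoid}
In cases {\rm(A)} and {\rm(P)}, let $y\in W^u(p)\setminus\{p\}$ and let $U$ be a neighborhood of $y$ disjoint from $\cO$. There is $\theta\in\Diff(M)$, supported in $U$ and arbitrarily close to the identity, such that the forward orbit of $y$ under $f\circ\theta$ does not accumulate on $p$.
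\end{lemm}

\begin{proof}[Proof of Proposition \ref{pert}]
Put $y_i:=\phi(u_i)$. These points lie on distinct nonperiodic orbits, whose $\alpha$-limit set is $\cO$. All our perturbations have the form $f\circ\theta$, where $\theta$ is supported in a small ball $U$ around one point $y_i$. We take the closure of $U$ disjoint from $\cO$ and from all the points $f^{-k}(y_j)$, with $k\ge1$ and $1\le j\le m$. By Proposition \ref{axis}(c), no point $\phi(u_j)$ and no frame $\Psi(u_j)$ is changed.

Say that $y_j$ is \emph{free} if $y_j\in B_f$ and $p\notin\omega(y_j)$. As $\omega(y_j)$ is closed and invariant, it is then disjoint from $W^u(p)$. So for $i\ne j$ we can, and do, take the closure of $U$ disjoint from the closure of the orbit of $y_j$. By Proposition \ref{field}(c), the point $y_j$ then remains free and $E_f(y_j)$ is unchanged.

\paragraph{Making the points free.}
We treat $y_1,\dots,y_m$ in turn. In cases (A) and (P), the point $y_i$ always belongs to $B_f$, and Lemma \ref{avoid} makes it free.

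In case (S), no forward orbit outside $\cO$ accumulates on the source $p$, so we only have to put $y_i$ in $B_f$. This point is wandering, so we can choose $U$ disjoint from all its forward images. As $B_f$ is dense, there is $\theta$ supported in $U$, arbitrarily close to the identity, with $\theta(y_i)\in B_f$. The closure of the forward $f$-orbit of $f(\theta(y_i))$ misses the support of $\theta$. By Proposition \ref{field}(c) this point belongs to $B_{f\circ\theta}$. By invariance, so does $y_i$.

\paragraph{Moving the planes.}
Suppose now that all the points are free. Choose disjoint balls $U_i$ around the $y_i$ as above, so small that the closure of $U_i$ meets the closure of the orbit of $y_i$ only at $y_i$. Let $R_i\in GL(T_{y_i}M)$ be close to the identity. There is $\theta$ supported in $\bigcup_iU_i$ such that $\theta(y_i)=y_i$ and $D_{y_i}\theta=R_i$. The balls being fixed, we can make $\theta$ tend to the identity in the $C^\infty$ topology when the $R_i$ do.

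For $f':=f\circ\theta$, Proposition \ref{field}(c) gives $E_{f'}(f(y_i))=E_f(f(y_i))$. By invariance,
\[E_{f'}(y_i)=R_i^{-1}\big(E_f(y_i)\big).\]
Since the frames are unchanged, the tuples $(\sigma_{f'}(u_i))_i$ fill a neighborhood of $(\sigma_f(u_i))_i$. One of them belongs to $G$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{avoid}]
We use the metric associated with the cones. Given $\delta_0>0$, call a pair $(x,z)$ of points of $V$ \emph{steep} if $0<d(x,z)\le\delta_0$ and $\exp_x^{-1}(z)\in\mathcal C(x)$. The cones are strictly invariant and expanded, and $V$ is compact. So there are constants $\delta_0,\eta>0$ and $K>\nu>1$ with the following property, for every $f'$ sufficiently $C^1$-close to $f$. If $(x,z)$ is steep and $d(z',f'(z))\le\eta\,d(x,z)$, then
\begin{equation}\label{steep}
\exp_{f'(x)}^{-1}(z')\in\mathcal C(f'(x))\quad\text{and}\quad
\nu\,d(x,z)\le d(f'(x),z')\le K\,d(x,z).
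\end{equation}

Put $R:=\mathrm{Lip}(f)/\eta$. Choose a unit vector $v\in E^u(y)$, and $k_0\ge1$ such that $\|Df^{k_0}(v)\|>R$. As $y$ is not periodic, we can reduce $U$ so that its closure misses $f(y),\dots,f^{k_0}(y)$. Let $X$ be a smooth vector field supported in $U$, with $\|X\|\le1$ and $X(y)=v$. Let $(\theta_t)_t$ be its flow, and put
\[f_t:=f\circ\theta_t,\qquad c_k(t):=f_t^k(y).\]
For every $z\in M$ we have $d(f_s(z),f_t(z))\le\eta R\,|s-t|$.

Say that an interval $J$ is \emph{good at time $k$} if, for all $s\neq t$ in $J$, the pair $(c_k(t),c_k(s))$ is steep and $d(c_k(t),c_k(s))\ge R|s-t|$. Fix $\delta\in(0,\delta_0/K)$ smaller than the distance between any two distinct points of $\cO$. The vector $c_{k_0}'(0)=Df^{k_0}(v)$ lies in the interior of the cone and its norm exceeds $R$. So every sufficiently small interval $J_0=[0,t_0]$ is good at time $k_0$, and $c_{k_0}(J_0)$ has diameter less than $\delta$. We take $t_0$ so small that the maps $\theta_t$, $t\in J_0$, are as close to the identity as required.

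Suppose that $J\subset J_0$ is good at time $k$ and that $c_k(J)$ has diameter less than $\delta$. Apply \eqref{steep} with $f'=f_t$, $x=c_k(t)$, $z=c_k(s)$ and $z'=c_{k+1}(s)$. We see that $J$ is good at time $k+1$, and that the diameter of its image is multiplied by at least $\nu$.

Consequently there is a first time $k_1>k_0$ at which $c_{k_1}(J_0)$ has diameter at least $\delta$, and $J_0$ is good at this time. The balls of radius $\delta/3$ around the points of $\cO$ are disjoint, so their union cannot contain this connected set. Pick a parameter whose image lies outside these balls. Choose a closed interval $J_1\subset J_0$ containing it, such that $c_{k_1}(J_1)$ has diameter exactly $\delta/6$. Then $c_{k_1}(J_1)$ is at distance at least $\delta/6$ from $\cO$.

We repeat this with $J_1$, and so on. We obtain nested closed intervals $J_j$ and increasing times $k_j$ such that, for $j\ge1$,
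\[d\big(c_{k_j}(J_j),\cO\big)\ge\delta/6,\qquad k_{j+1}-k_j\le1+\frac{\log6}{\log\nu}.\]
Let $t\in\bigcap_jJ_j$. The set $\cO$ is a periodic orbit of $f_t$. If the forward $f_t$-orbit of $y$ accumulated on $p$, it would stay at distance less than $\delta/6$ from $\cO$ during arbitrarily long intervals of time. This is impossible, so $\theta:=\theta_t$ is suitable.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

\subsection{First step: triviality at the periodic point}\label{first}

We say that $g$ is \emph{tangent to the identity to order $j$} at $x$ if $d(g(z),z)=O(d(z,x)^{j+1})$ as $z\to x$. For $j=0$ this means that $g(x)=x$.

\begin{prop}\label{local}
In each of the cases {\rm(A)}, {\rm(S)}, {\rm(P)}, and for every integer $N_0$, there is a nonempty open set $\cU'\subset\cU$ with the following property. For all $f\in\cU'$ and $g\in Z(f)$, there is $k\in\Z$ such that $f^{-k}g$ is tangent to the identity to order $N_0$ at $p$.
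\end{prop}

\begin{proof}
We perform the constructions of Section 1 with $N\ge N_0$.

\paragraph{The four-point test.}
The complexification of a $d$-plane $P\in\Gr$ has Pl\"ucker coordinates $P_I$ in the basis $(e_i)_i$. They are indexed by the subsets $I\subset\{1,\dots,n\}$ with $d$ elements, and are defined up to a common factor. A diagonal map $A$ multiplies $P_I$ by $\prod_{i\in I}a_i$. Let $\Gr^*$ be the open set of planes whose coordinates are all nonzero. On $\Gr^*$ we define
\[r(P):=\frac{P_{\{1\}\cup I_d}}{P_{\{2\}\cup I_d}},\qquad\text{where } I_d:=\{3,\dots,d+1\}\text{ and } I_1:=\emptyset.\]
Then $r(AP)=(a_1/a_2)\,r(P)$. Let $G$ be the set of quadruples $(P^1,P^2,P^3,P^4)$ in $(\Gr^*)^4$ such that
\[\frac{r(P^2)}{r(P^1)}\ne\frac{r(P^4)}{r(P^3)}.\]
The set $G$ is open. It is also dense in $\Gr^4$. Indeed, on each complex Grassmannian, no Pl\"ucker coordinate vanishes identically and $r$ is not constant, while every nonempty open subset of the real Grassmannian is Zariski dense.

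Say that $f$ \emph{excludes} $a\in\F^*$ if there are $u,v\in\F^*$ such that
\[\big(\sigma_f(u),\sigma_f(au),\sigma_f(v),\sigma_f(av)\big)\]
is defined and belongs to $G$. This notion has three properties.
\begin{itemize}
\item[(1)] The set of pairs $(f,a)$ such that $f$ excludes $a$ is open, by Property \ref{equiv}.
\item[(2)] If $g\in Z_p(f)$, then $f$ does not exclude $a(g)$. Indeed, by Property \ref{equiv}, both ratios would be equal to $a_1/a_2$.
\item[(3)] If $a\notin\lambda^\Z$, then some $f'$ arbitrarily close to $f$, with the same $\lambda$, excludes $a$. To see this, choose $u,v$ such that $u,au,v,av$ are distinct modulo $\lambda^\Z$, and apply Proposition \ref{pert}.
\end{itemize}

\paragraph{The compact group.}
Fix $f_0\in\cU$ and put $\lambda_0:=\lambda(f_0)$. The quotient $T:=\F^*/\lambda_0^\Z$ is a compact abelian Lie group of dimension one or two. Shrink $\cU$ around $f_0$ so that $\lambda(f)=\lambda_0e^{\epsilon(f)}$ for a small continuous function $\epsilon:\cU\to\F$. The formula
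\[\iota_f(a):=a\cdot\exp\Big(\epsilon(f)\,\frac{\log|a|}{\log|\lambda_0|}\Big)\]
defines an automorphism of $\F^*$. It is continuous in $(f,a)$ and sends $\lambda_0$ to $\lambda(f)$. We can therefore consider the subgroup
\[H_f:=\iota_f^{-1}\big(\{a(g):\ g\in Z_p(f)\}\big)\big/\lambda_0^\Z\ \subset\ T.\]

Let $\Theta$ be the set of $a\in\F^*$ whose class in $T$ is nontrivial and of finite order. It is countable and nonempty. For each $a\in\Theta$, the set of $f\in\cU$ which exclude $\iota_f(a)$ is open by (1) and dense by (3). By Baire's theorem, some $f_*\in\cU$ belongs to all these sets.

\begin{claim}
The group $H_f$ is trivial for every $f$ in a neighborhood of $f_*$.
\end{claim}

Otherwise there is a sequence $f_k\to f_*$ such that each $H_{f_k}$ is nontrivial. Along a subsequence, the closures of these groups converge in the Hausdorff topology to a closed subgroup $H$ of $T$. A small neighborhood of the identity in $T$ contains no nontrivial subgroup, so $H$ is nontrivial. Being a compact Lie group, $H$ contains a nontrivial element of finite order, which is the class of some $a\in\Theta$. Thus there are $b_k\to a$ and $g_k\in Z_p(f_k)$ with $a(g_k)=\iota_{f_k}(b_k)$. These numbers converge to $\iota_{f_*}(a)$, which $f_*$ excludes. By (1), $f_k$ excludes $a(g_k)$ for large $k$. This contradicts (2) and proves the Claim.

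\paragraph{The other eigenvalues.}
As $\Theta$ is nonempty, $\sigma_{f_*}(u)$ belongs to $\Gr^*$ for some $u$. Let $\cU'$ be an open neighborhood of $f_*$ on which $H_f$ is trivial and $\sigma_f(u)\in\Gr^*$.

Let $f\in\cU'$ and $g\in Z(f)$. After composing $g$ with a power of $f$, we can assume that it fixes $p$. As $H_f$ is trivial, after composing with a power of $h$ we can assume that $a(g)=1$. By Property \ref{equiv}, the map $A=D_pg$ then fixes the plane $\sigma_f(u)$, of some dimension $d$. All the coordinates of this plane are nonzero, so $\prod_{i\in I}a_i$ is the same for all the subsets $I$ with $d$ elements. Since $0<d<n$, exchanging one index shows that all the $a_i$ are equal. As $a_1=1$, we get $A=\mathrm{id}$. By Fact \ref{jet}, $g$ is tangent to the identity to order $N$ at $p$.
\end{proof}

\subsection{Second step: propagation along stable and unstable manifolds}

The following estimate is of a classical type (compare \cite{Ko,PY1}). We need to keep track of the orders, because the absence of resonances of all orders at a saddle is not an open condition.

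\begin{lemm}\label{prop}
Let $L>1$ be a Lipschitz constant of $f$ and $f^{-1}$. Let $\vartheta\in(0,1)$, and let $j,N\ge0$ be integers such that
\begin{equation}\label{order}
L^{j+2}\,\vartheta^{N-j}\le1.
\end{equation}
Suppose that $g\in Z(f)$ is tangent to the identity to order $N$ at $x$, and that $d(f^k(x),f^k(x'))=O(\vartheta^k)$ as $k\to+\infty$. Then $g$ is tangent to the identity to order $j$ at $x'$. The same holds with $f^{-1}$ in place of $f$.
\end{lemm}
\begin{proof}
As $g$ commutes with $f$, it is tangent to the identity to order $N$ at each point $f^k(x)$. By Taylor's formula and the compactness of $M$, there is $C$ such that
\[d(g(w),w)\le C\,d(w,f^k(x))^{N+1}\qquad\text{for all }w\in M,\ k\ge0.\]
Let $z$ be at a small distance $\rho>0$ from $x'$, and let $k$ be the largest integer such that $(\vartheta/L)^k\ge\rho$. Then $d(f^k(z),f^k(x))\le L^k\rho+O(\vartheta^k)=O(\vartheta^k)$. Consequently
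\[d(g(z),z)\le L^k\,d\big(g(f^k(z)),f^k(z)\big)=O\big(L^k\vartheta^{k(N+1)}\big).\]
By \eqref{order}, this is $O\big((\vartheta/L)^{k(j+1)}\big)=O(\rho^{j+1})$.
\end{proof}

\subsection{Conclusion in the Axiom $A$ case}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\cU\subset\cA(M)$ be open and nonempty. After shrinking it, we can choose periodic points $p_1,\dots,p_m$, one in each attractor, which depend continuously on $f\in\cU$. We can also choose a common Lipschitz constant $L$, and $\vartheta<1$ such that $d(f^k(x),f^k(p_i))=O(\vartheta^k)$ for all $f\in\cU$ and $x\in W^s(p_i)$. Let $N_0$ satisfy $L^2\vartheta^{N_0}\le1$.

We apply Proposition \ref{local} to $p_1,\dots,p_m$ in turn, shrinking $\cU$ each time. If the attractor of $p_i$ is nontrivial, we use case (A). If $p_i$ is a sink, we use case (S) for the inverse maps. This is legitimate, since inversion is a homeomorphism of $\cA(M)$ which does not change centralizers.

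Let $f$ belong to the resulting open set, and let $g\in Z(f)$. For each $i$ there is $k_i$ such that $f^{-k_i}g$ is tangent to the identity to order $N_0$ along the orbit of $p_i$. By Lemma \ref{prop} with $j=0$, we have $g=f^{k_i}$ on the stable manifold of this orbit. By density, this holds on the whole basin. The basin is open, so $g=f^{k_i}$ and $Dg=Df^{k_i}$ on its closure $M_i$.

If $k_i\ne k_l$, a point of $M_i\cap M_l$ would be a fixed point of $f^{k_i-k_l}$ with derivative equal to the identity. This is impossible, because all the periodic points of $f$ are hyperbolic. The closed sets $M_1,\dots,M_m$ cover the connected manifold $M$. Therefore all the $k_i$ are equal, and $g$ is a power of $f$.
\end{proof}

\subsection{Conclusion in the partially hyperbolic case}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\cU$ be a nonempty open set of accessible partially hyperbolic maps, with a hyperbolic periodic point $p$ depending continuously on $f$. We shrink it so that there are a common Lipschitz constant $L$ and a common contraction rate $\vartheta<1$, for $f$ on the strong stable leaves and for $f^{-1}$ on the strong unstable leaves.

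Each application of Lemma \ref{prop} loses some orders, so we first bound the number of applications. Let $K_l(f)$ be the set of points joined to $p$ by a chain of at most $l$ arcs of strong leaves, each of length at most $1$. Let $(D_m)_m$ be a countable basis of nonempty open sets of $M$. By continuity of the strong foliations, the set $\{(f,x):\ x\in K_l(f)\}$ is closed in $\cU\times M$. Thus each $K_l(f)$ is compact, and each set
\[\cU_{l,m}:=\{f\in\cU:\ D_m\subset K_l(f)\}\]
is closed in $\cU$. By accessibility, $M=\bigcup_lK_l(f)$. Baire's theorem in $M$ shows that the sets $\cU_{l,m}$ cover $\cU$. Baire's theorem in $\cU$ then shows that one of them has nonempty interior. We shrink $\cU$ to this interior, so that $l$ and $m$ are now fixed.

Put $j_0:=0$, and choose inductively $j_{i+1}$ such that \eqref{order} holds for $(j,N)=(j_i,j_{i+1})$. Let $\cU'$ be given by case (P) of Proposition \ref{local}, with $N_0=j_l$.

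Let $f\in\cU'$ and $g\in Z(f)$. After composition with a power of $f$, the map $g$ is tangent to the identity to order $j_l$ at $p$. By $l$ applications of Lemma \ref{prop}, it fixes every point of $K_l(f)$, and so it is the identity on the open set $D_m$. Hence the set of points at which $g$ is tangent to the identity to every order is nonempty. By Lemma \ref{prop} again, this set is saturated by both strong foliations. By accessibility it is equal to $M$, and so $g=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We use two results on $C^r$ partially hyperbolic diffeomorphisms with one dimensional center, valid for every finite $r\ge2$. By \cite{BHHTU}, those which have a $C^1$-neighborhood of accessible maps are $C^r$-dense. By \cite{GS}, any nonwandering point can be made periodic by an arbitrarily $C^r$-small perturbation.

Nonwandering points always exist, and a periodic point can be made hyperbolic by a further perturbation. So the maps which have both a $C^1$-neighborhood of accessible maps and a hyperbolic periodic point form a $C^1$-open set, which is $C^r$-dense for every finite $r$. By smoothing, its $C^\infty$ elements are dense in the $C^\infty$ topology. Theorem \ref{B} applies to them.
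\end{proof}

\end{document}
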